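\documentclass[11pt]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\cores}{cor}

\title[Groups with alternating composition factors]{Noether's problem for groups with alternating composition factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $k(x_1,\dots,x_m)^G$ is rational over an arbitrary field $k$ for every permutation group $G\subset S_m$ whose composition factors are alternating groups $A_n$ with $n=5$ or $n\geq9$. The factors $A_6$, $A_7$, $A_8$ may be allowed if one excludes three doubly transitive actions and the exceptional automorphisms of $A_6$. The latter restriction cannot be dropped: Noether's problem fails for a group with composition factors $A_5$ and $A_6$ over every field in which $-1$ is not a square.
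\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field, let $G$ be a finite group acting on a finite set $\Omega$, and let $k(x_\Omega)$ be the field of rational functions in variables $x_\omega$, $\omega\in\Omega$. Noether \cite{Noe13} asked whether $k(x_\Omega)^G$ is rational, that is, purely transcendental, over $k$. We write $k(G)$ for the invariant field of the regular action, and $B_kG$ for its stable birational type. The answer can be negative, by Swan \cite{Swa69} over $\QQ$ and by Saltman \cite{Sal84} over $\mathbb C$.

For the natural action of $A_n$, the problem was settled only recently. Maeda \cite{Mae89} treated $n=5$. Scavia \cite{Sca26} showed that $k(x_1,\dots,x_6)^{A_6}(t)$ is rational when $2,-3\in k^{\times2}$, and used a theorem of Plans \cite{Pla09} to reach $B_kA_7$ in characteristic zero. Scavia, Tschinkel and Zhang \cite{STZ26} then proved that $k(x_1,\dots,x_n)^{A_n}$ is rational for all $n$ and $k$. They deduced rationality for every representation of $A_n$ which has the natural one as a quotient, in particular for the regular representation.

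In this paper we pass from the natural action to general permutation actions, and from $A_n$ to iterated extensions of alternating groups. We say that a finite group is \emph{of alternating type} if each of its composition factors is isomorphic to $A_n$ for some $n\geq5$, which may depend on the factor. A normal subgroup $N$ of $G$ is \emph{admissible in $G$} if it is of alternating type and if, for every chief factor $M/M'\simeq A_n^r$ of $G$ with $M\subset N$, the normalizer in $G$ of each simple factor acts on that factor through $S_n\subset\Aut(A_n)$. The second condition is automatic for $n\neq6$. We call $G$ \emph{admissible} if it is admissible in itself.

\begin{theorem}\label{thm:main}
Let $k$ be a field, let $G$ be an admissible finite group, and let $\Omega$ be a finite $G$-set. Assume that no normal subgroup of $G$ has an orbit on which it acts as
\begin{equation}\label{eq:exceptions}
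A_6\text{ on $10$ points},\qquad A_7\text{ on $15$ points},\qquad\text{or}\qquad A_8\text{ on $15$ points}.
\end{equation}
Then $k(x_\Omega)^G$ is rational over $k$.
\end{theorem}

The case $G=A_n$, $|\Omega|=n$ is the theorem of \cite{STZ26} for $n\geq5$, on which our proof relies. The following special cases are immediate.

\begin{corollary}\label{cor:main}
Let $k$ be a field, and let $G$ be a finite group of alternating type.
\begin{enumerate}
\item If none of $A_6$, $A_7$, $A_8$ is a composition factor of $G$, then $k(x_\Omega)^G$ is rational for every finite $G$-set $\Omega$.
\item If $A_6$ is not a composition factor of $G$, then $k(G)$ is rational.
\item For $n\geq5$, the invariant field of every transitive action of $A_n$ is rational, except possibly for the actions \eqref{eq:exceptions}.
\end{enumerate}
\end{corollary}

For the regular action there is a relative statement, in which the quotient group is arbitrary.

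\begin{theorem}\label{thm:relative}
Let $k$ be a field, let $G$ be a finite group, and let $N$ be a normal subgroup which is admissible in $G$. Then $k(G)$ is rational over $k(G/N)$. In particular, $B_kG$ and $B_k(G/N)$ are stably birational.
\end{theorem}

Kang--Wang--Zhou \cite[Theorem~1.2]{KWZ15} solved Noether's problem over any field for the subgroups of $S_6$ not isomorphic to $A_5$, $S_5$ or $A_6$. For the transitive copies of $A_5$ and $S_5$, they obtained rationality over $\mathbb C$ and stable rationality in general. One step of our proof removes this last gap.

\begin{corollary}\label{cor:S6}
The field $k(x_1,\dots,x_6)^G$ is rational for every field $k$ and every subgroup $G\subset S_6$.
\end{corollary}

It is natural to ask whether admissibility is needed. It is: the exceptional automorphisms of $A_6$ produce counterexamples, for instance over $\QQ$ and over $\mathbb R$. We determine the fields over which unramified cohomology detects such counterexamples. A class is called \emph{constant} if it comes from $k$.

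\begin{theorem}\label{thm:exotic}
Let $k$ be a field of characteristic different from $2$.
\begin{enumerate}
\item If $-1\notin k^{\times2}$, there is an extension
\[
1\longrightarrow A_6^{450}\longrightarrow G\longrightarrow A_5\times A_5\longrightarrow1,
\]
independent of $k$, such that $H^3_{\mathrm{nr}}(k(G)/k,\ZZ/2)$ contains a nonconstant class. Hence $B_kG$ is neither stably rational nor retract rational.
\item If $-1\in k^{\times2}$ and $G$ is of alternating type, then all classes in $H^i_{\mathrm{nr}}(k(G)/k,\mu_m^{\otimes j})$ are constant, for all $i$, $j$ and all $m$ invertible in $k$.
\end{enumerate}
\end{theorem}

Two questions remain open. We do not know whether $B_kG$ is always stably rational in case (2). Nor do we know whether the actions \eqref{eq:exceptions} are true exceptions to Theorem~\ref{thm:main}; when they occur, the invariant field is still stably rational by Theorem~\ref{thm:relative}.

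Theorem~\ref{thm:exotic} rests on a solution of the embedding problem with kernel $A_6$. Identify $\Out(A_6)$ with $(\ZZ/2)^2$ by means of the characters $\delta$ and $\varepsilon$ of $\Aut(A_6)$ whose kernels are $S_6$ and $PGL_2(\FF_9)$, respectively. We write $\Gal_F$ for the absolute Galois group of a field $F$.

\begin{theorem}\label{thm:embedding}
Let $F$ be a field of characteristic different from $2$, let $d,e\in F^\times$, and let $\chi\colon\Gal_F\to\Out(A_6)$ be given by the quadratic characters $(d)$ and $(e)$. Then $\chi$ lifts to a continuous homomorphism $\Gal_F\to\Aut(A_6)$ if and only if
\[
(-1)\cup(d)\cup(e)=0\quad\text{in }H^3(F,\ZZ/2).
\]
\end{theorem}

For $d=e$, this says that $(d)$ lifts along $M_{10}\to\ZZ/2$ exactly when $d$ is a sum of four squares. The failure for $F=\QQ$ and $d=-1$ was used by Fried \cite[Theorem~2]{Fri26} to show that $A_6$ has no GAR-realization over $\QQ$. Higher cohomological obstructions to embedding problems were studied by Carlson--Schlank \cite{CS16}.

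We now describe the proofs. The generators of $k(x_1,\dots,x_n)^{A_n}$ found in \cite{STZ26} are transformed affinely by $S_n$. This allows us to descend a chief series using Hilbert's Theorem~90, as in the known results on wreath products \cite{Sal82,KWZ15} and in Matzat's method of GAR-realizations \cite[Chapter~IV]{MM99}. We obtain stable rationality, at the cost of $n-1$ additional variables for each composition factor $A_n$; see Proposition~\ref{prop:level}.

To prove Theorem~\ref{thm:main}, we must find these variables inside $k(x_\Omega)$. We collapse the minimal blocks of each orbit to points, and show that the old invariant field is rational over the new one. If the action on a block is not doubly transitive, we use a sublattice of large corank in the permutation lattice. The natural action of $A_n$ is treated directly, and the action of $A_5$ on six points is reduced to the natural one by means of the quintic del Pezzo surface. Collapsing at least halves each nontrivial orbit, and this frees enough variables for the rest of the group.

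For Theorem~\ref{thm:embedding}, we pass to a Sylow $2$-subgroup of $\Aut(A_6)$, for which the lifting problem turns out to be governed by a quadric threefold. Its twists are Pfister neighbors. For Theorem~\ref{thm:exotic}(1), we choose the extension so that the vanishing of the resulting symbols forces a further class to be unramified, without making it zero. This way of constructing unramified classes is due to Colliot-Th\'el\`ene--Ojanguren \cite{CTO89} and Peyre \cite{Pey93}; compare also Serre's examples in \cite[Part~I, \S33]{GMS03}.

\section{Proof of Theorem~\ref{thm:relative}}

Representations are finite-dimensional over $k$, and groups act on extensions of $k$ by $k$-automorphisms. For a representation $V$, we write $k(V)$ for the fraction field of its symmetric algebra, and $k(\PP(V))$ for the subfield of elements of degree zero. Thus $W\subset V$ gives $k(W)\subset k(V)$. We write $k\Omega$ for the span of the $x_\omega$.

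\subsection{The no-name lemma and the invariants of \texorpdfstring{$A_n$}{An}}

\begin{lemma}\label{lem:noname}
Let $L\subset E$ be fields with compatible actions of a finite group $G$, and assume that the action on $L$ is faithful. In each of the following cases, $E$ is generated over $L$ by algebraically independent $G$-invariant elements. In particular, $E^G$ is rational over $L^G$.
\begin{enumerate}
\item $E=L(y_1,\dots,y_d)$, where the $y_i$ are algebraically independent and $G$ preserves $L+Ly_1+\dots+Ly_d$.
\item $E=L(\PP(U_1)\times\dots\times\PP(U_r))$, where $U_1\oplus\dots\oplus U_r$ is a representation whose summands are permuted by $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is a standard form of Hilbert's Theorem~90; see \cite[Theorem~1]{HK95}. For (2), we may assume that $G$ permutes the summands transitively. By Galois descent, $L\otimes U_1$ has an $L$-basis $u_0,\dots,u_m$ fixed by the stabilizer of $U_1$. The $G$-translates of $u_1/u_0,\dots,u_m/u_0$ are algebraically independent generators of $E$ over $L$ which are permuted by $G$. Now apply (1).
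\end{proof}

\begin{proposition}[Scavia--Tschinkel--Zhang]\label{prop:STZ}
Let $k$ be a field, let $n\geq2$, and let $e_1=x_1+\dots+x_n$. There are $p,t_1,\dots,t_{n-2}\in k(x_1,\dots,x_n)$, homogeneous of degree zero, such that
\begin{align*}
k(x_1,\dots,x_n)^{A_n}&=k(e_1,p,t_1,\dots,t_{n-2}),\\
k(\PP^{n-1})^{A_n}&=k(p,t_1,\dots,t_{n-2}).
\end{align*}
The $t_j$ are symmetric, and odd permutations send $p$ to $-1-p$.
\end{proposition}

\begin{proof}
Let $m=\lfloor n/2\rfloor$, let $D=\operatorname{diag}(x_1,\dots,x_n)$, and let $M$ be the matrix with zero diagonal and entries $x_j/(x_i-x_j)$ for $i\neq j$. Let $c_j$ be the coefficient of $z^{n-2j}$ in $\det(zI-M)$, and let $b_j=\operatorname{tr}(DM^{2j})$. By \cite[Propositions~3 and~4, proof of Theorem~1]{STZ26},
\[
k(x_1,\dots,x_n)^{A_n}=k(p,c_2,\dots,c_m,b_0,\dots,b_{n-m-1}),
\]
where $p$ has degree zero and is sent to $-1-p$ by odd permutations. The $c_j$ and $b_j$ are symmetric, of degree $0$ and $1$ respectively, and $b_0=e_1$. Take for the $t_j$ the functions $c_2,\dots,c_m$ and $b_1/b_0,\dots,b_{n-m-1}/b_0$. The second equality follows from the first, because $e_1$ is transcendental over $k(\PP^{n-1})$.
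\end{proof}

\subsection{The number of additional variables}

If $N$ is of alternating type, with composition factors $A_{n_1},\dots,A_{n_c}$ counted with multiplicity, set
\[
\lambda(N)\coloneqq\sum_{i=1}^c(n_i-1).
\]

\begin{proposition}\label{prop:level}
Let $V$ be a faithful representation of a finite group $G$, and let $W\subset V$ be a subrepresentation. Assume that the kernel $N$ of the action on $W$ is admissible in $G$.
\begin{enumerate}
\item The field obtained by adjoining $\lambda(N)$ variables to $k(V)^G$ is rational over $k(W)^G$.
\item Suppose that there is a faithful subrepresentation $V_0$ with $W\subset V_0\subset V$ and $\dim V/V_0\geq\lambda(N)$. Then $k(V)^G$ is rational over $k(W)^G$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Choose normal subgroups $N=N_0\supset\dots\supset N_s=1$ of $G$ such that each $N_{j-1}/N_j\simeq A_{n_j}^{r_j}$ is a chief factor. The group $G$ permutes the $r_j$ simple factors transitively, and we identify each of them with the first one by conjugating with an element of $G$. By admissibility, conjugation then defines a homomorphism $G/N_j\to S_{n_j}\wr S_{r_j}$ which maps $N_{j-1}/N_j$ isomorphically onto $A_{n_j}^{r_j}$. Through it, $G$ acts on $X_j\coloneqq(\PP^{n_j-1})^{r_j}$. Set
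\[
L_j\coloneqq k(W)(X_1\times\dots\times X_j),\qquad X\coloneqq X_1\times\dots\times X_s.
\]
By induction, the kernel of the action of $G$ on $L_j$ is $N_j$.

By Proposition~\ref{prop:STZ}, the field $L_j^{N_{j-1}}$ is generated over $L_{j-1}$ by $r_j$ independent copies of $p,t_1,\dots,t_{n_j-2}$, and $G$ preserves the $k$-span of these generators and $1$. Lemma~\ref{lem:noname}(1), applied to $G/N_{j-1}$, shows that $L_j^G$ is rational over $L_{j-1}^G$. Hence $L_s^G$ is rational over $k(W)^G$.

The action on $L_s$ is faithful, so $k(V)(X)^G$ is rational over $L_s^G$ by Lemma~\ref{lem:noname}(1). By Lemma~\ref{lem:noname}(2), the same field is rational over $k(V)^G$, of transcendence degree $\dim X=\lambda(N)$.

(2) By Lemma~\ref{lem:noname}(1), $k(V)^G$ is obtained from $k(V_0)^G$ by adjoining $\dim V/V_0$ variables. Apply (1) to $V_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relative}]
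We may assume that $N\neq1$. Choose a subgroup $B\subset N$ of order $2$. It is not normal, since $N$ is of alternating type. Let $V$ be the regular representation, and let $W\subset V_0\subset V$ be spanned by the sums of the variables over the left cosets of $N$ and of $B$, respectively. Then $k(W)^G=k(G/N)$, the representation $V_0$ is faithful, and $\dim V/V_0=|G|/2$. Since $|A_n|\geq2(n-1)$ for $n\geq5$, we have $|N|\geq2\lambda(N)$. Thus Proposition~\ref{prop:level}(2) applies.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\subsection{The action of \texorpdfstring{$S_5$}{S5} on six points}

The next lemma is proved by a double fibration argument like that of \cite[\S3]{Sca26}. For the invariant theory of $S_5$ over $\mathbb C$, see Shepherd-Barron \cite{SB89}.

\begin{lemma}\label{lem:six}
Let $S_5\simeq PGL_2(\FF_5)$ permute $y_1,\dots,y_6$ transitively, permute $x_1,\dots,x_5$ naturally, and fix $t$. Over any field $k$, there is an $S_5$-equivariant $k$-isomorphism
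\[
k(y_1,\dots,y_6)\simeq k(x_1,\dots,x_5,t).
\]
\end{lemma}

\begin{proof}
Let $S=\overline M_{0,5}$ be the split quintic del Pezzo surface, with its faithful action of $S_5$. Let $z_1,\dots,z_m$ denote either the $x_i$ or the $y_i$. It suffices to show that $k(z_1,\dots,z_m)$ is equivariantly isomorphic to $k(S)$ with $m-2$ invariant variables adjoined.

Let $U$ be the span of the differences $z_i-z_j$, and let $L=k(\PP(U))$. The action on $L$ is faithful. Applying Lemma~\ref{lem:noname}(1) to both steps of
\[
L\subset L(z_1-z_2)\subset L(z_1-z_2,z_1)=k(z_1,\dots,z_m),
\]
we see that $k(z_1,\dots,z_m)$ is obtained from $L$ by adjoining two invariant variables. The same is true of $L(S)$. Indeed, $L(S)^{S_5}$ is the function field of a quintic del Pezzo surface over $L^{S_5}$, and such a surface is rational over any field by the theorem of Enriques and Swinnerton-Dyer; see \cite[Theorem~2.1]{VA13}. Hence $k(z_1,\dots,z_m)\simeq L(S)=k(S)(\PP(U))$ equivariantly, and we conclude by Lemma~\ref{lem:noname}(2).
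\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:S6}]
By \cite[Theorem~1.2]{KWZ15}, we may assume that $G$ is isomorphic to $A_5$, $S_5$ or $A_6$. In the first two cases $G$ either fixes a point or is transitive, and Lemma~\ref{lem:six} reduces the second possibility to the first. The natural actions are covered by Proposition~\ref{prop:STZ} and by the theorem on symmetric functions.
\end{proof}

\subsection{Primitive groups}

The socle of a finite primitive group is a power of a simple group. We use the following known facts about a primitive group $X$ on a set $\Delta$ with socle $A_n^t$, $n\geq5$.

\begin{enumerate}
\item[(P1)] \emph{We have $|\Delta|\geq n^t$.} By the O'Nan--Scott theorem \cite[Theorem~4.1A]{DM96}, $|\Delta|$ is either $m^t$, where $m$ is the index of a proper subgroup of $A_n$, or $|A_n|^s$ with $s\geq t/2$. Here $m\geq n$ and $|A_n|\geq n^2$.

\item[(P2)] \emph{If $X$ is doubly transitive, then $t=1$ and $(n,|\Delta|)$ is one of $(n,n)$, $(5,6)$, $(6,10)$, $(7,15)$, $(8,15)$.} See \cite[\S7.7]{DM96}.

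\item[(P3)] \emph{If $X$ is not doubly transitive, then the sum-zero submodule of $\QQ\Delta$ is reducible over $\QQ$.} Otherwise $X$ is almost simple and $3/2$-transitive, by Dixon \cite{Dix05}. By \cite[Theorem~1.2]{BGLPS13}, the only such groups with alternating socle which are not doubly transitive are $A_7$ and $S_7$ acting on $21$ pairs. For these, the sum-zero module has a summand of dimension $6$.
\end{enumerate}

\begin{lemma}\label{lem:count}
Let $N$ be a group of alternating type acting faithfully on a finite set $\Delta$.
\begin{enumerate}
\item If $N$ has $c$ orbits, then $\lambda(N)\leq|\Delta|-c$.
\item If $N\neq1$ is normal in a primitive group $X$ on $\Delta$, then the socle of $X$ is $A_n^t$ for some $n\geq5$ and $t\geq1$, and $\lambda(N)\leq tn-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Normal subgroups and quotients of $N$ are of alternating type, and $\lambda$ is additive in extensions. We prove both statements by induction on $|\Delta|$.

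(2) The group $N$ contains a minimal normal subgroup of $X$, so the socle $T$ has the stated form. Its centralizer in $X$ is trivial, and hence $N/(N\cap T)$ embeds in $\Out(A_n)\wr S_t$. Since $N/(N\cap T)$ has no nontrivial solvable normal subgroup, it embeds in $S_t$. We have $t<|\Delta|$ by (P1), so by induction
\[
\lambda(N)\leq t(n-1)+(t-1)=tn-1.
\]

(1) If $N$ is intransitive, write $\Delta=\Delta_1\sqcup\Delta_2$ with $\Delta_i$ nonempty and invariant. Apply the inductive hypothesis to the image of $N$ on $\Delta_1$ and to the kernel of this action. The kernel acts faithfully on $\Delta_2$, with at least as many orbits there as $N$, so the bound follows.

If $N$ is transitive and has a nontrivial system of $r$ blocks, let $K$ be the kernel of the action on the blocks. The intransitive case gives $\lambda(K)\leq|\Delta|-r$, and induction gives $\lambda(N/K)\leq r-1$. Finally, if $N\neq1$ is primitive, then (2) and (P1) give $\lambda(N)\leq tn-1\leq|\Delta|-1$.
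\end{proof}

\subsection{Collapsing the blocks of one orbit}

Let $\Omega$ be a finite $G$-set, and let $O\subset\Omega$ be an orbit with $|O|>1$. Choose a block $\Delta\subset O$ which is minimal subject to $|\Delta|>1$; we allow $\Delta=O$. Let $O'$ be the set of translates of $\Delta$, and set $\Omega'\coloneqq(\Omega\setminus O)\sqcup O'$.

\begin{proposition}\label{prop:collapse}
Assume that $G$ is admissible, and that no normal subgroup of $G$ has an orbit in $O$ of one of the types \eqref{eq:exceptions}. Then $k(x_\Omega)^G$ is $k$-isomorphic to a rational extension of $k(x_{\Omega'})^G$.
\end{proposition}

\begin{proof}
The hypotheses pass to the image of $G$ on $\Omega$, so we may assume that the action is faithful. Set $V=k\Omega$ and $r=|O'|$. Let $W\simeq k\Omega'$ be the subspace spanned by the variables outside $O$ and by the sums of the variables over the $r$ blocks. The kernel $N$ of the action on $W$ is admissible in $G$. It acts faithfully on $O$ and preserves each block. If $N=1$, we conclude by Lemma~\ref{lem:noname}(1), so assume that $N\neq1$.

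Let $X$ be the group induced on $\Delta$ by its stabilizer $G_\Delta$. It is primitive, by the minimality of $\Delta$. As $G$ is transitive on the blocks, the group $N^\Delta$ induced by $N$ on $\Delta$ is a nontrivial normal subgroup of $X$; in particular it is transitive. By Lemma~\ref{lem:count}(2), $X$ has socle $A_n^t$. Filter $N$ by the kernels of its actions on the union of the first $i$ blocks, for $0\leq i\leq r$. The successive quotients are isomorphic to normal subgroups of $N^\Delta$, so
\begin{equation}\label{eq:lambdaN}
\lambda(N)\leq r\lambda(N^\Delta)\leq r(tn-1).
\end{equation}
If $X$ is doubly transitive, then $t=1$ and $N^\Delta=A_n$. By (P2) and our hypothesis, there are three cases.

\smallskip
\emph{Case 1: $X$ is not doubly transitive.} By (P3), we may write
\[
\QQ\Delta=\QQ\oplus M_1\oplus M_2,\qquad0<\dim M_1\leq\dim M_2,
\]
as a module over $X$. Every nontrivial normal subgroup of $X$ is transitive, and therefore acts nontrivially on both $M_1$ and $M_2$. We claim that $\dim M_2\geq tn-1$. For $t=1$, this holds because a nontrivial representation of $A_n$ over $\QQ$ has dimension at least $n-1$. For $t\geq2$, (P1) gives $\dim M_2\geq(n^t-1)/2\geq tn-1$.

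The lattice $\Lambda\coloneqq\ZZ\Delta\cap(\QQ\oplus M_1)$ is saturated in $\ZZ\Delta$, so $\Lambda\otimes k$ is a $G_\Delta$-submodule of $k\Delta$. Let $V_0$ be the span of its translates and of the variables outside $O$. Then $W\subset V_0$, and by \eqref{eq:lambdaN}
\[
\dim V/V_0=r\dim M_2\geq\lambda(N).
\]
Let $K\subset N$ be the kernel of the action of $G$ on $V_0$. The image of $K$ in $GL(\Lambda)$ is trivial if $\operatorname{char}(k)=0$. If $\operatorname{char}(k)=\ell>0$, it is a finite group which is trivial modulo $\ell$, hence an $\ell$-group; since $K$ is of alternating type, it is again trivial. Thus the normal subgroup $K^\Delta$ of $X$ acts trivially on $M_1$, so $K^\Delta=1$. By transitivity on the blocks, $K=1$. Proposition~\ref{prop:level}(2) now applies.

\smallskip
\emph{Case 2: $|\Delta|=n$ and $N^\Delta=\Alt(\Delta)$.} The group $N$ is a subdirect product of $r$ copies of $A_n$. By Scott's lemma \cite[p.~328]{Sco80}, $N=T_1\times\dots\times T_s$, where $T_j\simeq A_n$ and on each block exactly one $T_j$ acts nontrivially. The group $G$ permutes the $T_j$ transitively. Hence $N$ is a minimal normal subgroup, and the support of each $T_j$ consists of $c=r/s$ blocks.

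Suppose that $c=1$. Apply Proposition~\ref{prop:STZ} to each block. The copies of $e_1$ lie in $W$, so $k(V)^N$ is generated over $k(W)$ by $r$ independent copies of $p,t_1,\dots,t_{n-2}$. These are transformed affinely by $G/N$, and we conclude by Lemma~\ref{lem:noname}(1).

Suppose that $c\geq2$. Let $\Delta_1$ and $\Delta_2=g\Delta_1$ be blocks in the support of $T_j$. Then $g$ normalizes $T_j$, and by admissibility it acts on $T_j$ through $S_n$. Therefore the $n$ point stabilizers of $T_j$ on $\Delta_2$ are the same subgroups as those on $\Delta_1$. The support of $T_j$ is thus an $n\times c$ array: its columns are the blocks, and its rows are the sets of points with a given stabilizer in $N$. The group $G$ permutes the rows of the $s$ arrays, and $N$ permutes them faithfully. Hence the span $V_0$ of $W$ and of the row sums is a faithful subrepresentation. In each array, the row sums and column sums span a space of dimension at most $n+c-1$. It follows that
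\[
\dim V/V_0\geq s(n-1)(c-1)\geq s(n-1)=\lambda(N),
\]
and Proposition~\ref{prop:level}(2) applies.

\smallskip
\emph{Case 3: $|\Delta|=6$ and $N^\Delta\simeq A_5$.} Then $X\subset PGL_2(\FF_5)\simeq S_5$. Let $G_\Delta$ act on $\widetilde\Delta=\{1,\dots,5\}$ through this inclusion, and set
\[
\widetilde O\coloneqq G\times^{G_\Delta}\widetilde\Delta,\qquad\widetilde\Omega\coloneqq(\Omega\setminus O)\sqcup\widetilde O.
\]
Apply Lemma~\ref{lem:six} to $\Delta$, and transport the isomorphism to the other blocks. This gives a $G$-equivariant isomorphism $k(x_\Omega)\simeq k(x_{\widetilde\Omega\sqcup O'})$. Since $O'$ is a quotient of $\widetilde O$, the action on $\widetilde\Omega$ is faithful. By Lemma~\ref{lem:noname}(1), $k(x_\Omega)^G$ is isomorphic to a rational extension of $k(x_{\widetilde\Omega})^G$. Collapsing the translates of $\widetilde\Delta$ in $\widetilde\Omega$ gives $\Omega'$ again, and we conclude by Case~2.
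\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:collapse} once to each nontrivial orbit of $\Omega$, and let $\overline\Omega$ be the resulting $G$-set. Then $k(x_\Omega)^G$ is isomorphic to the field obtained from $k(x_{\overline\Omega})^G$ by adjoining $|\Omega|-|\overline\Omega|$ variables. Let $c$ be the number of orbits, and let $\overline G$ be the image of $G$ on $\overline\Omega$; this group is admissible. Every nontrivial orbit has been at least halved, so by Lemma~\ref{lem:count}(1)
\[
|\Omega|-|\overline\Omega|\geq|\overline\Omega|-c\geq\lambda(\overline G).
\]
The theorem follows from Proposition~\ref{prop:level}(1), applied to $\overline G$ with $V=k\overline\Omega$ and $W=0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:embedding}}

From now on, all fields have characteristic different from $2$. Identify $A_6$ with $PSL_2(\FF_9)$, and $\Aut(A_6)$ with $P\Gamma L_2(\FF_9)$; then $S_6=P\Sigma L_2(\FF_9)$. Let $P\subset\Aut(A_6)$ be the stabilizer of $\{0,\infty\}\subset\PP^1(\FF_9)$. It has index $45$, and consists of the maps $x\mapsto cx^j$ with $c\in\FF_9^\times$ and $j\in\{\pm1,\pm3\}$. Thus
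\[
P=\langle\zeta\rangle\rtimes\{\sigma_1,\sigma_3,\sigma_5,\sigma_7\},\qquad\zeta^8=1,\qquad\sigma_j\zeta\sigma_j^{-1}=\zeta^j.
\]
Since $-1$ is a square in $\FF_9$, the group $D\coloneqq P\cap A_6$ is $\langle\zeta^2,\sigma_7\rangle$, of order $8$. We have $P/D=\Out(A_6)$, and $(\delta,\varepsilon)$ takes the value $(1,0)$ on $\zeta$ and $(0,1)$ on $\sigma_5$.

The group $P$ acts faithfully on the algebra $R=k[\zeta]/(\zeta^4+1)$: the element $\zeta$ acts by multiplication, and $\sigma_j$ by the automorphism $\zeta\mapsto\zeta^j$. Let $E$ be the function field of the affine space $\A^4_k$ underlying $R$.

\begin{proposition}\label{prop:quadric}
We have $E^D=k(h,y_0,y_1,y_2,y_3)$, where the generators are subject to the single relation
\begin{equation}\label{eq:quadric}
2+2y_0^2-2y_1^2-y_2^2+y_3^2=0.
\end{equation}
The group $P/D$ acts on $h,y_0,y_1,y_2,y_3$ by signs, through the characters $\varepsilon$, $0$, $\delta$, $\varepsilon$, $\delta+\varepsilon$, respectively.
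\end{proposition}

\begin{proof}
Let $z\in R\otimes E$ be the generic element, and write its norms to the three quadratic subalgebras as
\begin{align*}
n_1&\coloneqq z\,\sigma_5(z)=a_1+b_1\zeta^2,\\
n_2&\coloneqq z\,\sigma_7(z)=a_2+b_2(\zeta-\zeta^3),\\
n_3&\coloneqq z\,\sigma_3(z)=a_3+b_3(\zeta+\zeta^3).
\end{align*}
The $a_i$ and $b_i$ are nonzero quadratic forms in the coordinates of $z$. The norm of $z$ to $E$ is
\begin{equation}\label{eq:norm}
\nu=a_1^2+b_1^2=a_2^2-2b_2^2=a_3^2+2b_3^2.
\end{equation}
Write $n_1^2=\nu(u+v\zeta^2)$, so that $u=(a_1^2-b_1^2)/\nu$, $v=2a_1b_1/\nu$ and $u^2+v^2=1$. Define
\[
h\coloneqq v/b_3,\qquad y_0\coloneqq hb_2,\qquad y_1\coloneqq u,\qquad y_2\coloneqq ha_2,\qquad y_3\coloneqq ha_3.
\]
The substitution $z\mapsto\zeta z$ sends $(n_1^2,n_2,n_3)$ to $(-n_1^2,n_2,-n_3)$. Among the $a_i$ and $b_i$, the substitution $z\mapsto\sigma_5(z)$ changes only the signs of $b_2$ and $b_3$, and $z\mapsto\sigma_7(z)$ changes only those of $b_1$ and $b_3$. This gives the stated action. In particular, $E'\coloneqq k(h,y_0,y_1,y_2,y_3)$ is contained in $E^D$. By \eqref{eq:norm},
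\[
2-2y_1^2=2v^2=2h^2b_3^2=y_2^2-2y_0^2-y_3^2,
\]
which is \eqref{eq:quadric}.

The field $E'$ contains $a_2$, $b_2$, $a_3$, $u$, $\nu$ and $b_3^2$. Hence $E'(b_3)$ contains $v$, $a_1^2=\nu(1+u)/2$ and $a_1b_1$. Thus $E''\coloneqq E'(b_3,a_1)$ has degree at most $4$ over $E'$ and contains all the $a_i$ and $b_i$. Since $z^2=n_1n_2n_3/\nu$, all the products $\sigma_i(z)\sigma_j(z)$ lie in $R\otimes E''$. The coordinates of $z$ are the traces of the elements $\zeta^{-i}z/4$, so all their pairwise products lie in $E''$. Therefore $[E:E'']\leq2$, so $[E:E']\leq8=|D|$ and $E'=E^D$. Finally, $E^D$ has transcendence degree $4$ and the polynomial in \eqref{eq:quadric} is irreducible, so there is no other relation.
\end{proof}

\begin{corollary}\label{cor:linear}
If $-1\in k^{\times2}$, then $E^D$ is generated over $k$ by four algebraically independent elements on which $P$ acts by signs.
\end{corollary}

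\begin{proof}
Let $i^2=-1$, and set $s_j=y_j/(y_0-i)$ for $j=1,2,3$. Equation \eqref{eq:quadric} becomes $2(y_0+i)/(y_0-i)=2s_1^2+s_2^2-s_3^2$. Hence $E^D=k(h,s_1,s_2,s_3)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embedding}]
If $F$ is finite, both conditions hold. Assume that $F$ is infinite, and apply Proposition~\ref{prop:quadric} with $k=F$. Let $Z\subset\PP^4_F$ be the smooth quadric obtained by homogenizing \eqref{eq:quadric}. There is a dense $P$-invariant open subset $Y\subset\A^4_F$ on which $P$ acts freely, and such that $Y/D$ is equivariantly isomorphic to an open subset of $\A^1_F\times Z$.

We claim that $\chi$ lifts to $P$ if and only if the twist ${}^\chi(Y/D)$ has an $F$-point. If $\varphi$ is a lift, then ${}^\varphi Y$ is a dense open subset of an affine space by Hilbert's Theorem~90. It therefore has an $F$-point, which maps to an $F$-point of ${}^\chi(Y/D)$. Conversely, lift an $F$-point of ${}^\chi(Y/D)$ to a point $y\in Y(F_{\mathrm{sep}})$. The equations $\gamma(y)=\varphi(\gamma)^{-1}y$, for $\gamma\in\Gal_F$, define a homomorphism $\varphi\colon\Gal_F\to P$ lifting $\chi$.

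A smooth isotropic quadric is rational, so its $F$-points are dense. Thus $\chi$ lifts to $P$ if and only if ${}^\chi Z$ is isotropic. This quadric is defined by the form
\[
\langle2,2,-2d,-e,de\rangle.
\]
Since $\langle2,2\rangle\simeq\langle1,1\rangle$, this is a five-dimensional subform of the Pfister form $\langle1,1\rangle\otimes\langle1,-d\rangle\otimes\langle1,-e\rangle$. Hence it is isotropic if and only if the Pfister form is. By Merkurjev--Suslin \cite[Theorem~12.2]{MS82}, this happens if and only if $(-1)\cup(d)\cup(e)=0$.

It remains to show that the symbol vanishes when $\chi$ lifts to $\Aut(A_6)$. In that case $\Gal_F$ has an orbit of odd length on $\Aut(A_6)/P$. Over the corresponding odd-degree extension, a conjugate of the lift takes values in $P$. It still lifts $\chi$, because $\Out(A_6)$ is abelian. So the symbol vanishes over an extension of odd degree, and hence over $F$.
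\end{proof}

\section{Proof of Theorem~\ref{thm:exotic}}

We write $H^i(F)$ for $H^i(F,\ZZ/2)$, we denote cup products by juxtaposition, and we set $\rho\coloneqq(-1)\in H^1(k)$.

\subsection{The group}

Let $V_4\subset A_4\subset A_5$ be the Klein four-group. Conjugation by $A_4$ permutes the three nonzero characters $V_4\to\ZZ/2$ cyclically. Let $\xi\mapsto\xi'$ be one of the two cyclic permutations of order $3$, and fix a nonzero character $\theta$. Set
\[
Q\coloneqq A_5\times A_5,\qquad\Sigma\coloneqq V_4\times V_4,
\]
so that $[Q:\Sigma]=225$. For a character $\xi$ of $V_4$, let $\xi_1$ and $\xi_2$ be its pullbacks to $\Sigma$ under the two projections. Consider the homomorphisms
\[
\psi_1\coloneqq(\theta_1,\theta_2),\qquad\psi_2\coloneqq(\theta_1+\theta_2,\ \theta_1'+\theta_2')
\]
from $\Sigma$ to $(\ZZ/2)^2=\Out(A_6)$.

Choose representatives $g_i$ for $Q/\Sigma$, and for $q\in Q$ write $qg_i=g_{q(i)}s_i(q)$ with $s_i(q)\in\Sigma$. The permutation $i\mapsto q(i)$ and the elements $\psi_j(s_i(q))$ define the induced homomorphism $Q\to\Out(A_6)\wr S_{225}$. Taking $j=1,2$ together, we obtain $Q\to\Out(A_6)\wr S_{450}$. We define
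\[
G\coloneqq Q\times_{\Out(A_6)\wr S_{450}}\bigl(\Aut(A_6)\wr S_{450}\bigr).
\]
This is an extension of $Q$ by $A_6^{450}$.

\begin{lemma}\label{lem:lifting}
Let $F/k$ be a field extension and let $\varphi\colon\Gal_F\to\Sigma\subset Q$ be a continuous homomorphism. Use $\varphi$ to view the characters of $\Sigma$ as classes in $H^1(F)$. Then $\varphi$ lifts to $G$ if and only if
\begin{equation}\label{eq:symbols}
\rho\,\xi_1\eta_2=0\qquad\text{and}\qquad\rho\,(\xi_1+\eta_2)(\xi_1'+\eta_2')=0
\end{equation}
in $H^3(F)$, for all nonzero characters $\xi,\eta$ of $V_4$.
\end{lemma}

\begin{proof}
For a finite group $\Gamma$, the homomorphisms $\Gal_F\to\Gamma\wr S_r$ over a given permutation action are classified, up to conjugation by $\Gamma^r$, by the conjugacy classes of the induced homomorphisms from the point stabilizers to $\Gamma$, one for each orbit. This is Shapiro's lemma. Since $\Aut(A_6)^r\to\Out(A_6)^r$ is surjective, $\varphi$ lifts to $G$ if and only if, for all $g\in Q$ and $j=1,2$, the homomorphism
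\[
\varphi^{-1}(g\Sigma g^{-1})\longrightarrow\Out(A_6),\qquad\gamma\longmapsto\psi_j(g^{-1}\varphi(\gamma)g)
\]
lifts to $\Aut(A_6)$.

The normalizer of $V_4$ in $A_5$ is $A_4$, and distinct conjugates of $V_4$ intersect trivially. If a component of $g$ is not in $A_4$, then the corresponding component of $\varphi$ is trivial on $\varphi^{-1}(g\Sigma g^{-1})$. Replacing that component of $g$ by $1$ then only extends the displayed homomorphism to a larger group. So it suffices to consider $g\in A_4\times A_4$. For these $g$ the homomorphisms are defined on all of $\Gal_F$, and they are the pairs $(\xi_1,\eta_2)$ and $(\xi_1+\eta_2,\xi_1'+\eta_2')$. Now apply Theorem~\ref{thm:embedding}.
\end{proof}

\subsection{The unramified class}

Let $w\in H^2(A_5,\ZZ/2)$ be the second Stiefel--Whitney class of the permutation representation $\mathbb R^5$. The restriction of this representation to $V_4$ contains each nontrivial character once, so $w|_{V_4}=\sum_{\xi\neq0}\xi\xi'$. Let $w_1$ be the pullback of $w$ to $Q$ under the first projection. For a field $F\supset k$ and a homomorphism $\Gal_F\to G$, let $\varphi$ be its projection to $Q$, and set
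\[
\alpha\coloneqq\rho\,\varphi^*(w_1)\in H^3(F).
\]
This is a cohomological invariant of $G$-torsors in the sense of \cite{GMS03}, and it vanishes on the trivial torsor.

\begin{lemma}\label{lem:unramified}
The class $\alpha$ has zero residue at every discrete valuation of $F$ which is trivial on $k$.
\end{lemma}

\begin{proof}
We may assume that $F$ is complete. Passing to a separable extension of odd degree does not affect the vanishing of the residue, because the ramification index and the residue degree are both odd. As $[Q:\Sigma]$ is odd, we may therefore assume, after conjugation, that $\varphi$ takes values in $\Sigma$.

By \eqref{eq:symbols}, we have $\rho\xi_1\xi_1'=\rho\eta_2\eta_2'$ for all nonzero $\xi$ and $\eta$. Thus these six classes are equal. Since $\alpha$ is the sum of three of them,
\[
\alpha=\rho\,\xi_1\xi_1'=\rho\,\eta_2\eta_2'\qquad\text{for all nonzero }\xi,\eta.
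\]
If all the $\xi_1$, or all the $\eta_2$, are unramified, then so is $\alpha$. Otherwise, choose $\eta$ such that $\eta_2$ is ramified. The residue of $\xi_1$ is a nonzero additive function of $\xi$ with values in $\ZZ/2$. Hence there is exactly one nonzero $\xi$ such that $\xi_1$ is unramified. Then $\xi_1'$ is ramified, so $\xi_1'+\eta_2$ is unramified. The first equation of \eqref{eq:symbols} gives
\[
\alpha=\rho\,\xi_1(\xi_1'+\eta_2),
\]
which is a product of unramified classes.
\end{proof}

\begin{lemma}\label{lem:nonzero}
If $-1\notin k^{\times2}$, then $\alpha\neq0$ for some $G$-torsor over some extension of $k$.
\end{lemma}

\begin{proof}
Let $F_0$ be the field of rational functions in four variables over $k$. Define $\varphi\colon\Gal_{F_0}\to\Sigma$ by letting $\theta_1,\theta_1',\theta_2,\theta_2'$ be the square classes of the variables. Let $I\subset H^3(F_0)$ be the subgroup generated by the eighteen symbols in \eqref{eq:symbols}, and let $F$ be obtained from $F_0$ by passing successively to the function fields of the corresponding Pfister quadrics. By Lemma~\ref{lem:lifting}, $\varphi$ lifts to $G$ over $F$.

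By Arason \cite[Satz~5.6]{Ara75}, the kernel of the restriction map on $H^3$ to the function field of a $3$-fold Pfister quadric is generated by its symbol. By induction, the kernel of $H^3(F_0)\to H^3(F)$ is $I$. It remains to prove that $\rho\varphi^*(w_1)\notin I$.

By the identity $x^2=\rho x$ for $x\in H^1(F_0)$, the $H^*(k)$-subalgebra generated by $\theta_1,\theta_1',\theta_2,\theta_2'$ is spanned by the square-free monomials. Taking iterated residues shows that these form a basis. For an element of degree $3$ in this subalgebra, let $\tau\in H^1(k)$ be the sum of the coefficients of $\theta_1\theta_1'$ and of $\theta_2\theta_2'$. The three products $\xi_i\xi_i'$ are
\[
\theta_i\theta_i',\qquad\theta_i\theta_i'+\rho\theta_i',\qquad\theta_i\theta_i'+\rho\theta_i.
\]
Hence $\tau(\rho\xi_i\xi_i')=\rho$, while $\tau(\rho\xi_1\eta_2)=0$. It follows that $\tau$ vanishes on $I$, whereas $\tau(\rho\varphi^*(w_1))=3\rho=\rho\neq0$.
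\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exotic}(1)]
By Lemma~\ref{lem:unramified}, the value of $\alpha$ on the generic $G$-torsor lies in $H^3_{\mathrm{nr}}(k(G)/k,\ZZ/2)$. An invariant is determined by this value \cite[Part~I, Theorem~12.3]{GMS03}. If the value were constant, then $\alpha$ would be a constant invariant. It would then be zero, as it vanishes on the trivial torsor, and this contradicts Lemma~\ref{lem:nonzero}. The last assertion follows because the unramified classes of a retract rational field are constant \cite[Proposition~2.15]{Mer08}.
\end{proof}

\subsection{Fields containing a square root of \texorpdfstring{$-1$}{-1}}

We work one prime at a time, as Merkurjev \cite[Theorem~6.1]{Mer20} did for $A_n$.

\begin{lemma}\label{lem:wreath}
Let $T$ be a normal subgroup of a finite group $\Gamma$. Assume that $\Gamma$ has a faithful representation $U$ such that $k(U)^T=k(s_1,\dots,s_m)$, where the $s_j$ are algebraically independent and $\Gamma$ preserves $k+ks_1+\dots+ks_m$. Let $H$ be a finite group, and let $H\to\Gamma\wr S_r$ be a homomorphism which maps a normal subgroup $M$ isomorphically onto $T^r$. Then $B_kH$ and $B_k(H/M)$ are stably birational.
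\end{lemma}

\begin{proof}
Let $W$ be a faithful representation of $H/M$. Then $W\oplus U^r$ is a faithful representation of $H$, and $k(W\oplus U^r)^M$ is generated over $k(W)$ by $r$ copies of the $s_j$. Apply Lemma~\ref{lem:noname}(1) to $H/M$.
\end{proof}

The assumption on $(\Gamma,T)$ holds for $(S_n,A_n)$ by Proposition~\ref{prop:STZ}, and for $(P,D)$ when $-1\in k^{\times2}$ by Corollary~\ref{cor:linear}. It also holds for $(T,T)$ whenever $B_kT$ is stably rational, since we may add trivial summands to $U$.

\begin{proposition}\label{prop:local}
Assume that $-1\in k^{\times2}$. Let $G$ be of alternating type, let $\ell\neq\operatorname{char}(k)$ be a prime, and set $k'=k(\mu_\ell)$. Then $G$ has a subgroup $H$ of index prime to $\ell$ such that $B_{k'}H$ is stably rational. If $\ell$ is odd, we may take for $H$ a Sylow $\ell$-subgroup.
\end{proposition}

\begin{proof}
We use induction on $|G|$. Let $N\simeq A_n^r$ be a minimal normal subgroup, and consider the conjugation map $G\to\Aut(A_n)\wr S_r$.

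Suppose that $\ell=2$, so that $k'=k$. Choose $\overline H\subset G/N$ by induction, and let $G_1\subset G$ be its inverse image. If $n\neq6$, take $H=G_1$ and apply Lemma~\ref{lem:wreath} to $(S_n,A_n)$. If $n=6$, let $H\subset G_1$ be the inverse image of $P\wr S_r$. Since $\Aut(A_6)=A_6P$, we have $G_1=NH$, $H\cap N=D^r$ and $[G_1:H]=45^r$. Apply Lemma~\ref{lem:wreath} to $(P,D)$.

Suppose that $\ell$ is odd. A Sylow $\ell$-subgroup $T$ of $A_n$ is a product of iterated wreath products of $\ZZ/\ell$. Since $B_{k'}(\ZZ/\ell)$ is stably rational, repeated use of Lemma~\ref{lem:wreath} shows that $B_{k'}T$ is too. As $\Out(A_n)$ is a $2$-group, $T\wr S_r$ has index prime to $\ell$ in $\Aut(A_n)\wr S_r$. After a conjugation in the latter group, a Sylow $\ell$-subgroup $H$ of $G$ therefore maps into $T\wr S_r$, and $H\cap N$ maps isomorphically onto $T^r$. The quotient $H/(H\cap N)$ is a Sylow $\ell$-subgroup of $G/N$. Apply Lemma~\ref{lem:wreath} to $(T,T)$ over $k'$.
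\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exotic}(2)]
We may assume that $m$ is a power of a prime $\ell$. Let $H$ and $k'$ be as in Proposition~\ref{prop:local}, let $V$ be the regular representation of $G$, and set $F=k(V)^G$ and $F'=k'(V)^H$. Let $\beta\in H^i_{\mathrm{nr}}(F/k,\mu_m^{\otimes j})$. Its restriction to $F'$ is unramified. Since $F'$ is stably rational over $k'$, this restriction comes from a class $c\in H^i(k',\mu_m^{\otimes j})$; see \cite[\S1]{CTO89}. Taking corestrictions, we obtain
\[
[F':F]\,\beta=[G:H]\,\cores_{k'/k}(c)_F.
\]
The degree $[F':F]=[G:H][k':k]$ is prime to $\ell$, so $\beta$ is constant.
\end{proof}

\end{document}
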